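\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\roman*)}}
\setlist[enumerate,2]{label=\textup{(\alph*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\af}{\mathfrak a}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\cf}{\mathfrak c}
\newcommand{\df}{\mathfrak d}
\newcommand{\ef}{\mathfrak e}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pf}{\mathfrak p}
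\newcommand{\qf}{\mathfrak q}
\newcommand{\rf}{\mathfrak r}
\newcommand{\sfr}{\mathfrak s}
\newcommand{\uf}{\mathfrak u}
\newcommand{\vf}{\mathfrak v}
\newcommand{\wf}{\mathfrak w}
\newcommand{\ub}{\overline{\mathfrak u}}
\newcommand{\vb}{\overline{\mathfrak v}}
\newcommand{\qb}{\overline{\mathfrak q}}
\newcommand{\lfn}{\mathfrak l_{\mathrm n}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\title[Classification by degenerations of rank one]
{Classification of real spherical pairs\\ by their degenerations of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gf$ be a real reductive Lie algebra with minimal parabolic subalgebra $\pf$. We show that an algebraic subalgebra $\hf$ with $\gf=\hf+\pf$, reductive or not, is determined by its degenerations of rank one. Conversely, a set of such degenerations comes from some $\hf$ if and only if all its subsets with at most three elements do.
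\end{abstract}

\maketitle

\section{Introduction}

\subsection{Real spherical pairs}

Let $G$ be the group of real points of a connected reductive algebraic group over $\R$, with Lie algebra $\gf$. A subalgebra $\hf\subset\gf$, or the pair $(\gf,\hf)$, is \emph{real spherical} if $\hf$ is transversal to some minimal parabolic subalgebra. It is \emph{absolutely spherical} if $\hf_\C$ is transversal to some Borel subalgebra of $\gf_\C$. The second property implies the first, but not conversely.

The real spherical pairs with $\hf$ reductive were classified by Knop, Kr\"otz, Pecher and Schlichtkrull \cite{KKPS1,KKPS2}. Without reductivity, lists of subalgebras are impractical even over $\C$. There Luna \cite{Lu} proposed to describe a spherical subgroup by its spherical system, a collection of data attached to the spherical roots. Uniqueness was proved by Losev \cite{Lo}, and the proof of existence was completed by Bravi and Pezzini \cite{BP}; see also \cite{CF}. Real forms can then be studied by descent \cite{BG}.

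That theory does not reach the real spherical pairs which are not absolutely spherical. To our knowledge the non-reductive ones among them have been classified only for $\gf$ simple of real rank one \cite{Ki,KM}. In this paper we prove a uniqueness theorem and an existence theorem which cover all algebraic real spherical subalgebras of all $\gf$.

\subsection{Main result}

Fix a Cartan involution $\theta$ and a minimal parabolic subgroup $P=MAN$. By a \emph{type} we mean a pair $(\qf,\cf)$ as follows: $\qf=\lf+\uf\supset\pf$ is a parabolic subalgebra with $\theta$-stable Levi part $\lf$, and $\cf\subset\lf$ is an algebraic subalgebra containing the sum $\lfn$ of the non-compact simple ideals of $\lf$. A subalgebra $\hf$ has this type if
\[
\hf+\qf=\gf,\qquad \hf\cap\qf=\cf .
\]
Then $\hf+\pf=\gf$, because $\qf=\pf+\lfn$. Put $\ub=\theta\uf$, let $\df$ be the orthogonal complement of $\cf$ in $\lf$, and let $\pr:\gf\to\df+\uf$ be the projection along $\cf+\ub$. A subalgebra of type $(\qf,\cf)$ is a graph
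\begin{equation}\label{graph}
\hf_T=\cf+\{X+TX\mid X\in\ub\},\qquad T\in\Hom_\cf(\ub,\df+\uf).
\end{equation}
We call it \emph{standard} if it is algebraic and $T$ is orthogonal to the maps $X\mapsto\pr[X,Y]$, for $Y$ in the centralizer $\uf^\cf$ of $\cf$ in $\uf$. This only selects representatives: every algebraic real spherical subalgebra is conjugate to a standard one (Proposition \ref{standard}).

Let $\af_L=\af\cap\mathfrak z(\lf)$, and let $\Pi$ be the set of simple roots of $\af_L$ in $\uf$. Decompose $T=\sum T_\mu$ into weight vectors for $\af_L$. The $\mu$ with $T_\mu\ne0$ generate a polyhedral cone in $\R_{\ge0}\Pi$, the \emph{cone of $\hf_T$}. A standard subalgebra whose cone is a ray will be called an \emph{atom}.

If $\hf=\hf_T$ is standard and we keep only the $T_\mu$ on one edge of its cone, we obtain an atom, which is a limit of $A$-conjugates of $\hf$. These atoms are the \emph{degenerations of rank one} of $\hf$, and we write $\cS(\hf)$ for the set of them. A set of atoms is \emph{realizable} if it equals $\cS(\hf)$ for some standard $\hf$. For a set $\cS$ of atoms and $J\subset\Pi$, let $\cS_J$ consist of the members whose ray lies in the span of $J$.

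\begin{theorem}\label{main}
Fix a type $(\qf,\cf)$.
\begin{enumerate}
\item A standard subalgebra $\hf$ of this type is uniquely determined by $\cS(\hf)$.
\item For a set $\cS$ of atoms of this type the following are equivalent:
\begin{enumerate}
\item $\cS$ is realizable,
\item every subset of $\cS$ with at most three elements is realizable,
\item $\cS_J$ is realizable for every $J\subset\Pi$ with $|J|\le3$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Call a triple $(\qf,\cf,\cS)$ with property (b) a \emph{real spherical system}.

\begin{corollary}\label{bijection}
The $P$-conjugacy classes of algebraic subalgebras $\hf\subset\gf$ with $\gf=\hf+\pf$ are in natural bijection with the $MA$-orbits of real spherical systems.
\end{corollary}

\begin{remark}\label{intro remark}\

1. The $G$-conjugacy class of $\hf$ contains finitely many of these $P$-conjugacy classes, one for each open $P$-orbit on $G/N_G(\hf)$.

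2. The atoms are described in Proposition \ref{atoms}. Each comes either from a reductive real spherical pair, and hence from \cite{KKPS1,KKPS2}, or from a compact linear group with an open orbit on a sphere.

3. Atoms can vary in continuous families (Remark \ref{moduli}). Therefore real spherical systems, unlike Luna's systems, cannot be replaced by discrete data.

4. The theorem reduces the existence problem to triples of atoms. We do not tabulate the realizable triples. Luna's axioms involve only two spherical roots at a time, and we do not know whether pairs would suffice in (b). In (c) the number three is optimal (Remark \ref{sharp}).
\end{remark}

\subsection{Method of proof}

For $J\subset\Pi$ let $\qf_J=\lf_J+\uf_J\supset\qf$ be the parabolic subalgebra whose Levi part is generated by $\lf$ and the root spaces of $\pm J$. If $\hf$ has type $(\qf,\cf)$, its \emph{localization} $\hf^J$ is the projection of $\hf\cap\qf_J$ to $\lf_J$. It has type $(\qf\cap\lf_J,\cf)$. Our first step is the following gluing theorem, proved in Section \ref{sec glue}.

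\begin{theorem}\label{glue}
Fix a type $(\qf,\cf)$.
\begin{enumerate}
\item A standard subalgebra is determined by its localizations $\hf^J$ with $|J|\le2$.
\item For every $J$ with $|J|\le3$ let a standard subalgebra $\hf(J)\subset\lf_J$ of type $(\qf\cap\lf_J,\cf)$ be given, such that $\hf(J)^I=\hf(I)$ for $I\subset J$. Then there is a standard subalgebra $\hf\subset\gf$ with $\hf^J=\hf(J)$ for all these $J$.
\end{enumerate}
\end{theorem}

For $\qf=\pf$, for instance, only Levi subalgebras of semisimple real rank at most three are involved.

We regard $\hf_T$ as a deformation of $\hf_0=\cf+\ub$. The point is that a weight in the $i$-th cohomology of the deformation complex involves at most $i+1$ simple roots (Proposition \ref{support}). To pass from Theorem \ref{glue} to Theorem \ref{main} we must exclude free parameters in the interior of a two-dimensional cone. This is done in Section \ref{sec two}, where the compactness of $M$ and the algebraicity of $\hf$ are used. No classification of spherical pairs enters the proofs.

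Several ideas are taken from earlier work. The graph \eqref{graph}, its cone and its degenerations are those of \cite{Br,KKSS,DKKS}, formed at a particular base point. Localization at simple roots is due to Luna, and the cohomological theory of deformations of subalgebras to Nijenhuis and Richardson (see \cite{Ri}). Complex spherical varieties were treated as deformations of horospherical ones in \cite{AB,CF,ACF}, by means of invariant Hilbert schemes. Our induction over simple roots is modelled on Demazure's proof of Bott's theorem \cite{De}.

\subsection{Motivation}

Among algebraic homogeneous spaces of $G$, the real spherical ones are characterized by finiteness of multiplicities \cite{KO}, whether or not the stabilizer is reductive. Moreover, the Plancherel theory of such a space is built from that of its boundary degenerations \cite{DKKS}, and these lead out of the reductive class. Harmonic analysis therefore calls for a description of all real spherical pairs, preferably in terms of these degenerations.

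\section{Generalities}

\subsection{Notation}

Let $\gf=\kf+\sfr$ be the Cartan decomposition. Fix a non-degenerate symmetric form $B$ on $\gf$, invariant under $G$ and $\theta$, such that $\la X,Y\ra=-B(X,\theta Y)$ is positive definite. For $\lambda\in\af^*$ define $h_\lambda\in\af$ by $B(h_\lambda,\cdot)=\lambda$. The restricted root spaces are denoted by $\gf^\delta$. A non-zero $X\in\gf^{-\delta}$ generates with $\theta X$ a copy of $\mathfrak{sl}(2,\R)$. Hence
\begin{equation}\label{inj}
\ad X\ \text{ is injective on $\gf^\lambda$ whenever }\la\lambda,\delta\ra>0 .
\end{equation}

Fix a type $(\qf,\cf)$. There is an orthogonal decomposition into ideals $\lf=\lfn\oplus\lf_{\mathrm c}\oplus\af_L$ with $\lf_{\mathrm c}\subset\mf$. Being algebraic, $\cf$ contains the elliptic and hyperbolic parts of its elements, so it is the sum of its intersections with these ideals. In particular $\cf$ is $\theta$-stable and reductive in $\gf$, and $\df\subset\mf+\af_L$ is centralized by $\lfn$.

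We embed $\af_L^*$ in $\af^*$ through extension by zero on $\af\cap\lfn$. The weight spaces of $\af_L$ are denoted by $\gf_\mu$. We use the standard facts that the elements of $\Pi$ are linearly independent with pairwise non-positive inner products, and that the $\gf_\alpha$, $\alpha\in\Pi$, generate $\uf$. For $\mu=\sum n_\alpha\alpha\in\N_0\Pi$ put $\supp\mu=\{\alpha\mid n_\alpha>0\}$. We write $\nu\le\mu$ if $\mu-\nu\in\N_0\Pi$.

\subsection{The deformation complex}

Identify $\gf/\hf_0$ with $\df+\uf$ and set
\[
C^i=\Hom_\cf(\textstyle\bigwedge^i\ub,\gf/\hf_0),
\]
with the differential $d$ of $\ub$-cohomology and the inner product induced by $\la\cdot,\cdot\ra$. As $\cf$ acts completely reducibly, the cohomology $\cH^i$ of this complex is a subspace of $H^i(\ub,\gf/\hf_0)$. The weights $\mu$ of $\af_L$ in $C^i$ lie in $\N_0\Pi$ and are non-zero if $i>0$. They vanish on $\cf\cap\af_L$, so
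\begin{equation}\label{hmu}
h_\mu\in\df\quad\text{for every weight $\mu$ of $C^i$.}
\end{equation}

For $T\in C^1$ and $X\in\ub$ write $\tilde X=X+TX$. Let $\pi_T$ be the projection onto $\df+\uf$ along the subspace $\hf_T$. Define $F(T)\in C^2$ by
\[
F(T)(X_1,X_2)=\pi_T[\tilde X_1,\tilde X_2].
\]
Then $\hf_T$ is a subalgebra if and only if $F(T)=0$, in which case we call $T$ a \emph{solution}. We call $T$ \emph{normalized} if $T\perp dC^0$. Since $dC^0=d(\uf^\cf)$, the standard subalgebras are the algebraic $\hf_T$ with $T$ a normalized solution.

\begin{lemma}\label{MC}
Let $T,T'\in C^1$.
\begin{enumerate}
\item $F(T)_\mu-dT_\mu$ is a polynomial in the $T_\nu$ with $\nu<\mu$.
\item If $F(T)_\nu=0$ for all $\nu<\mu$, then $dF(T)_\mu=0$.
\item If $T\neq T'$ are normalized solutions and $\mu$ is a minimal weight of $T-T'$, then $T_\mu-T'_\mu$ is a cocycle with non-zero class in $\cH^1$.
\end{enumerate}
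\end{lemma}

\begin{proof}
Let $W_-$ denote the $\ub$-component of $W\in\gf$. Then $\pi_TW=\pr W-TW_-$. Thus $F$ is an $A_L$-equivariant polynomial map with $F(0)=0$ and linear part $d$. This gives (i), because the weights of $C^1$ lie in $\N_0\Pi\setminus\{0\}$.

Put $\Phi=F(T)$ and $X_{12}=[\tilde X_1,\tilde X_2]_-$. Then $[\tilde X_1,\tilde X_2]\equiv\tilde X_{12}+\Phi(X_1,X_2)$ modulo $\cf$. We apply $\pi_T$ to the Jacobi identity and use $[\cf,\hf_T]\subset\hf_T$ to obtain
\[
\sum_{\text{cyclic}}\Big(\pi_T[\tilde X_3,\Phi(X_1,X_2)]+\Phi(X_3,X_{12})\Big)=0 .
\]
As a function of independent variables $T$ and $\Phi$, the left side is equivariant, polynomial in $T$ and linear in $\Phi$. For $T=0$ it equals $d\Phi$. Its component of weight $\mu$ gives (ii).

In (iii) the difference is a cocycle by (i). It is non-zero and orthogonal to $dC^0$.
\end{proof}

\subsection{Standard subalgebras}

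The group $U^\cf=\exp\uf^\cf$ acts on $C^1$ by $\hf_{u\cdot T}=\Ad(u)\hf_T$.

\begin{lemma}\label{gauge}
For every $T\in C^1$ there is exactly one $u\in U^\cf$ for which $u\cdot T$ is normalized. In particular the action is free.
\end{lemma}

\begin{proof}
We first show that $d$ is injective on $\uf^\cf$. Let $Y\in\uf^\cf\cap\gf_\mu$ with $dY=0$. Then $W=[\theta Y,Y]$ lies in $\hf_0\cap\lf=\cf$, so $B(W,W)=B(\theta Y,[Y,W])=0$. Since $W\in\sfr$, we get $W=0$. Hence $0=B(W,h_\mu)=|\mu|^2|Y|^2$ and $Y=0$.

For $u\in U^\cf$ the map $p_u:X\mapsto(\Ad(u)X)_-$ is unipotent on $\ub$, and
\[
u\cdot T=\pr\circ\Ad(u)\circ(1+T)\circ p_u^{-1}.
\]
Thus $(Y,T)\mapsto\exp(Y)\cdot T$ is an $A_L$-equivariant polynomial map with linear part $T-dY$. Its component of weight $\mu$ is $T_\mu-dY_\mu$ plus a polynomial in the $T_\nu,Y_\nu$ with $\nu<\mu$. Orthogonality to $dC^0$ therefore determines the $Y_\mu$ recursively.
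\end{proof}

We recall the local structure theorem \cite[Thm.~2.3]{KKS} in infinitesimal form. If $\hf$ is algebraic and $\gf=\hf+\pf$, there is a parabolic subalgebra $\qf\supset\pf$ with a Levi subalgebra $\lf$ such that $\lfn\subset\hf\cap\qf\subset\lf$.

\begin{proposition}\label{standard}
Every algebraic subalgebra $\hf$ with $\gf=\hf+\pf$ is $P$-conjugate to a standard subalgebra of some type. If $p\in P$ and both $\hf$ and $\Ad(p)\hf$ are standard, then they have the same $\qf$, and $p\in MA(N\cap L)$. In particular they are conjugate under $MA$.
\end{proposition}

\begin{proof}
The Levi subalgebras of $\qf$ are conjugate under $U$. Hence the first assertion follows from the local structure theorem and Lemma \ref{gauge}.

If $\hf$ has type $(\qf,\cf)$, then $\hf\cap\nf=\lf\cap\nf$. The image of this space in $\nf/[\nf,\nf]$ is $P$-stable and determines $\qf$. So $\hf$ and $\Ad(p)\hf$ have the same $\qf$.

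Write $p=umn$ with $u\in U$, $m\in MA$ and $n\in N\cap L$. Then $n$ normalizes $\hf$. Moreover $\Ad(m)\hf$ is standard: $M$ acts by isometries, $A_L$ acts by scalars on weight spaces, and $\af\cap\lfn\subset\hf$. We may thus assume $p=u$. Now $\cf$ and $\Ad(u)\cf$ both lie in $\lf$, so $\Ad(u)X-X\in\lf\cap\uf=0$ for $X\in\cf$. Hence $u\in U^\cf$, and $u=1$ by Lemma \ref{gauge}.
\end{proof}

\subsection{Degenerations and localizations}\label{sec deg}

For $J\subset\Pi$ and a cochain $T$, let $T_J$ be the sum of the $T_\mu$ with $\supp\mu\subset J$. A cochain of such a weight vanishes when one argument lies in $\theta\uf_J$, and it takes values in $\lf_J$. These cochains therefore form the deformation complex of $\lf_J$, with the same differential and inner product. We have
\begin{equation}\label{FJ}
F(T_J)=F(T)_J\qquad(T\in C^1)
\end{equation}
by equivariance. If $\hf=\hf_T$ is a subalgebra, then $\hf_{T_J}=\hf^J+\theta\uf_J$.

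\begin{lemma}\label{algebraic}
A subalgebra $\hf$ of type $(\qf,\cf)$ is algebraic if and only if $\hf^{\{\alpha\}}$ is algebraic for all $\alpha\in\Pi$.
\end{lemma}

\begin{proof}
Intersections and images of algebraic subalgebras are algebraic, so the condition is necessary.

For the converse note that an element $Y\in\uf$ which normalizes $\hf$ satisfies $[Y,\cf]\subset\hf\cap\uf=0$. It is then zero by Lemma \ref{gauge}. Put $\bfr_\alpha=\hf\cap\qf_{\{\alpha\}}$. Its algebraic hull normalizes $\hf$ and lies in the algebraic subalgebra $\hf^{\{\alpha\}}+\uf_{\{\alpha\}}=\bfr_\alpha+\uf_{\{\alpha\}}$. Hence $\bfr_\alpha$ is algebraic.

The $\gf_{-\alpha}$ generate $\ub$, so the terms of lowest degree in the iterated brackets of the $\tilde X$, $X\in\gf_{-\alpha}$, span $\ub$. Therefore $\cf$ and the $\bfr_\alpha$ generate $\hf$. A subalgebra generated by algebraic subalgebras is algebraic \cite[\S7]{Bo}.
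\end{proof}

Let $\hf=\hf_T$ be standard and let $\Gamma$ be a face of its cone. Then $T_\Gamma=\sum_{\mu\in\Gamma}T_\mu$ is a limit of $A_L$-conjugates of $T$, so it is a normalized solution. Each $(T_\Gamma)_{\{\alpha\}}$ is $0$ or $T_{\{\alpha\}}$. By Lemma \ref{algebraic} the subalgebra $\hf_{T_\Gamma}$ is thus standard. This justifies the definition of $\cS(\hf)$. The atoms of $\hf_{T_\Gamma}$ are those of $\hf$ whose rays lie in $\Gamma$. In particular
\begin{equation}\label{SJ}
\cS(\hf_{T_J})=\cS(\hf_T)_J .
\end{equation}

The smallest weight occurring in an atom will be called its \emph{leading weight}. It is a weight of $\cH^1$, by Lemma \ref{MC}(iii) with $T'=0$.

\section{The weights of the deformation complex}

\begin{proposition}\label{support}\
\begin{enumerate}
\item Every weight $\mu$ of $\cH^i$ satisfies $|\supp\mu|\le i+1$.
\item Let $\mu$ be a weight of $\cH^1$ whose support consists of two roots $\alpha,\beta$. If $\la\mu,\alpha\ra>0$, then $\mu=\beta+k\alpha$ for some $k\ge1$.
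\end{enumerate}
\end{proposition}

\begin{proof}
Put $\qb=\theta\qf$. The module $\gf/\hf_0$ is an extension of $\gf/\qb$ by $\lf/\cf$, on which $\af_L+\ub$ acts trivially. For (i) it thus suffices to show that
\begin{align}
|\supp\mu|&\le i &&\text{for the weights $\mu$ of }H^i(\ub,\R),\label{s1}\\
|\supp\mu|&\le i+1 &&\text{for the weights $\mu$ of }H^i(\ub,\gf/\qb).\label{s2}
\end{align}
We prove this by induction on $i$, for all parabolic subalgebras $\qf\supset\pf$ simultaneously.

Let $0\ne\mu\in\N_0\Pi$. Since $\la\mu,\mu\ra>0$, there is $\alpha\in\Pi$ with $\la\mu,\alpha\ra>0$. Fix any such $\alpha$. Write $\qf'=\lf'+\uf'$ for $\qf_{\{\alpha\}}$, put $\vb=\ub\cap\lf'$, and let $\mu'$ be the restriction of $\mu$ to $\af_{L'}=\ker\alpha$. Then $|\supp\mu|\le|\supp\mu'|+1$.

We claim that $\mu$ does not occur in $E^{\vb}$ for any finite dimensional $\lf'$-module $E$ on which $\af$ is diagonalizable. Otherwise the $\mu$-weight space of $E^{\vb}$, which is an $\lf$-module, would contain an $\af$-weight vector killed by $\theta\nf\cap\lf'$. Its weight $\lambda$ is antidominant for $\lf'$. The functional $\alpha\in\af^*$ is dominant for $\lf'$ and lies in the span of the roots of $\lf'$, so it is a non-negative combination of the simple ones. Thus $\la\mu,\alpha\ra=\la\lambda,\alpha\ra\le0$, a contradiction.

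Consider the Hochschild--Serre spectral sequence
\[
H^p\big(\vb,H^j(\ub',V)\big)\ \Longrightarrow\ H^{p+j}(\ub,V).
\]
For $V=\R$ and $V=\gf/\qb'$ the inner cohomology is an $\lf'$-module. By the claim the terms with $p=0$ do not contain $\mu$. Hence, if $\mu$ occurs in $H^i(\ub,V)$, then $\mu'$ occurs in $H^j(\ub',V)$ for some $0\le j<i$. With $V=\R$ this proves \eqref{s1}.

Now let $\mu$ occur in $H^i(\ub,\gf/\qb)$. Then it occurs in $H^i(\ub,\gf/\qb')$ or in $H^i(\ub,\qb'/\qb)$. In the first case $\mu'$ occurs in $H^j(\ub',\gf/\qb')$ with $j<i$, and $|\supp\mu'|\le i$ by induction. In the second case we use that $\af_{L'}+\ub'$ acts trivially on $\qb'/\qb$. The spectral sequence shows that $\mu'$ occurs in $H^j(\ub',\R)$ with $j\le i$, and $|\supp\mu'|\le i$ by \eqref{s1}. This proves \eqref{s2}.

In the situation of (ii), $\mu$ occurs in $H^1(\ub,\gf/\qb)$ by \eqref{s1}, and $\mu'\neq0$. We have just seen that $\mu'$ occurs in $H^0(\ub',\gf/\qb')$ or in $H^1(\ub',\R)$. Since $\gf/\qb'\simeq(\ub')^*$, both spaces are dual to $\ub'/[\ub',\ub']$. So $\mu'$ is a simple root, which gives (ii).
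\end{proof}

\section{Gluing from Levi subalgebras}\label{sec glue}

\begin{proof}[Proof of Theorem \ref{glue}]
Let $T\neq T'$ be normalized solutions. By Lemma \ref{MC}(iii) and Proposition \ref{support}, a minimal weight of $T-T'$ has a support $J$ with $|J|\le2$. Then $T_J\ne T'_J$, which proves (i).

In (ii) let $T(J)$ be the normalized solution which defines $\hf(J)$. For $|\supp\mu|\le3$ put $T_\mu=T(\supp\mu)_\mu$. However the other components of $T$ are chosen, the compatibility gives $T_J=T(J)$ for $|J|\le3$. By \eqref{FJ} we then have $F(T)_\mu=0$ whenever $|\supp\mu|\le3$.

We treat the remaining weights $\mu$ of $C^1\oplus C^2$ in order of increasing height. Suppose that the $T_\nu$ have been chosen with $F(T)_\nu=0$ for all $\nu<\mu$. Let $\Phi$ be the value of $F(T)_\mu$ for $T_\mu=0$. It is a cocycle by Lemma \ref{MC}(ii). Since $|\supp\mu|\ge4$, it is a coboundary by Proposition \ref{support}. Choose $T_\mu\perp dC^0$ with $dT_\mu=-\Phi$. By Lemma \ref{MC}(i) this makes $F(T)_\mu$ vanish and leaves the components treated earlier unchanged.

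After finitely many steps $T$ is a normalized solution. The subalgebra $\hf_T$ is algebraic by Lemma \ref{algebraic}.
\end{proof}

\begin{remark}\label{sharp}
Both numbers in Theorem \ref{glue} are optimal. Let $\gf=\mathfrak{sl}(2,\R)^3$ with the Killing form, standard triples $e_i,h_i,f_i$ and simple roots $\alpha_i$. Take $\qf=\pf$ and $\cf=\R(h_2-h_3)$. Then
\[
\cf+\operatorname{span}\{f_1+e_1+h_2+h_3,\ f_2,\ f_3\}
\quad\text{and}\quad
\cf+\operatorname{span}\{f_1,\ f_2+e_3,\ f_3+e_2\}
\]
are atoms, with leading weights $\alpha_1$ and $\alpha_2+\alpha_3$. The second has the same localizations as $\hf_0$ for $|J|\le1$.

Together the two atoms define compatible data for all $|J|\le2$. No weight of $C^1$ has full support. A subalgebra with these localizations would thus contain $f_1+e_1+h_2+h_3$ and $f_2+e_3$, hence their bracket $2(e_3-f_2)$, and hence $e_3$. This is impossible.
\end{remark}

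\section{The case of two simple roots}\label{sec two}

Throughout this section we assume that $\Pi=\{\alpha,\beta\}$ and $h_\alpha,h_\beta\in\df$. We fix a weight $\mu$ of $\cH^1$ with $\supp\mu=\Pi$ and $\la\mu,\alpha\ra>0$. By Proposition \ref{support} we have $\mu=\beta+k\alpha$ with $k\ge1$. Put
\[
\lf'=\lf_{\{\alpha\}},\qquad \vf=\uf\cap\lf',\qquad\vb=\theta\vf,\qquad V=\bigoplus_{j\ge0}\gf_{\beta+j\alpha},
\]
and write $Xy=[X,y]$ for $X\in\lf'$ and $y\in V$. Define $Z_0,Z_1\in\R h_\alpha+\R h_\beta\subset\df$ by
\[
\alpha(Z_0)=1,\quad\mu(Z_0)=0,\qquad\alpha(Z_1)=0,\quad\mu(Z_1)=1 .
\]
Then $Z_1$ is central in $\lf'$ and acts as the identity on $V$.

\subsection{First order extensions}

Let $S$ be a solution with $S=S_{\{\alpha\}}$. By a \emph{first order extension} of $S$ we mean an element $D\in C^1$ with weights in $\beta+\N_0\alpha$ which is annihilated by the derivative of $F$ at $S$. If $T$ is a solution, then $\sum_jT_{\beta+j\alpha}$ is a first order extension of $T_{\{\alpha\}}$. This follows from the equivariance of $F$ under $\exp\R Z_1$.

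The condition on $D$ says that the map $\hf_S\to\gf/\hf_S$ which kills $\cf$ and sends $X+SX$ to $DX$ is a cocycle of $\hf_S$. Put $\hf'=\hf_S\cap\lf'$, and let $\ef$ be the $B$-orthogonal space of $\hf'$ in $\lf'$. The cocycle restricts to a map $\phi:\hf'\to V$. Further $D(\theta V)\subset\df+\vf$, and we define $\psi:\ef\to V$ by
\[
B(\psi(W),v)=B(Dv,W)\qquad(W\in\ef,\ v\in\theta V).
\]
The pair $(\phi,\psi)$ determines $D$.

For $X\in\hf'$ and $v\in\theta V$ the cocycle identity reads $D[X,v]\equiv[X,Dv]-[v,\phi(X)]$ modulo $\hf'$. Pairing it with $W$ gives
\begin{equation}\label{star}
\psi([X,W])=X\psi(W)+W\phi(X)\qquad(X\in\hf',\ W\in\ef).
\end{equation}
Each $y\in V^\cf$ gives a \emph{trivial pair} $\phi(X)=Xy$, $\psi(W)=-Wy$, which satisfies \eqref{star}. For $S=0$ it corresponds to $D=dy$.

\subsection{The weight $\mu$}

Let $\Delta$ be the irreducible component of the restricted root system of $\lf'$ which contains the roots of $\vf$. Exactly one of its simple roots is not a root of $\lf$. We denote it by $\tilde\alpha$.

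\begin{lemma}\label{shape}
The weight $\mu$ is a restricted root, $\la\mu,\tilde\alpha^\vee\ra=1$, and one of the following holds:
\begin{enumerate}
\item $\Delta$ has type $\mathsf A_n$ with $n\ge1$, $\tilde\alpha$ is an end of the diagram, and $k=1$;
\item $\Delta$ has type $\mathsf C_n$ with $n\ge2$, $\tilde\alpha$ is the short end of the diagram, and $k=2$.
\end{enumerate}
Moreover, if $S=0$ and $D$ is a cocycle of weight $\mu$ with non-zero class, then $\psi(Z_0)\ne0$.
\end{lemma}

\begin{proof}
Let $S=0$ and let $D$ be such a cocycle. Then $\ef=\df+\vb$, the map $\psi$ is $\cf$-equivariant, and $\psi(\df)\subset\gf_\mu$. Put $Y=\psi(Z_0)$. By adding the trivial pair of $y=\psi(Z_1)$ we achieve $\psi(Z_1)=0$ without changing $Y$. Then \eqref{star} with $W=Z_1$ gives $\phi=0$. With $W=Z_0$ it gives $\psi(X)=\frac1jXY$ for $X\in\gf_{-j\alpha}$, $j\ge1$. With $W\in\vb$ it now gives
\begin{equation}\label{quad}
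XX'Y=\frac{j}{i+j}\,[X,X']Y\qquad(X\in\gf_{-i\alpha},\ X'\in\gf_{-j\alpha},\ i,j\ge1).
\end{equation}

Since $\gf_{-\alpha}$ and $\gf_{-\beta}$ generate $\ub$, the space $\gf_{-\mu}$ is spanned by $(\ad\gf_{-\alpha})^k\gf_{-\beta}$. By duality
\begin{equation}\label{nonzero}
(\gf_{-\alpha})^ky\ne0\qquad(0\neq y\in\gf_\mu).
\end{equation}
If $Y=0$, then $\psi(\vb)=0$, and $\gf_{-\alpha}$ kills $\psi(\df)$ by \eqref{star}. This forces $\psi=0$, so the class of $D$ is zero. Hence $Y\neq0$. As $Y$ centralizes $\lfn$, it lies in $\gf^\mu$, and $\mu$ is a restricted root.

Let $\delta$ be a root of $\vf$ and $0\ne X\in\gf^{-\delta}$. Then $\la\mu,\delta\ra>0$, and $X^2Y=0$ by \eqref{quad}. A vector of positive weight for $\mathfrak{sl}(2,\R)$ which is killed by the square of the lowering operator is a highest weight vector of weight one. Therefore
\[
\la\mu,\delta^\vee\ra=1\quad\text{and}\quad\gf^\delta Y=0\qquad\text{for all roots $\delta$ of $\vf$.}
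\]
In particular $\Delta$ is reduced, since otherwise its highest root and half of that root would both occur in $\vf$. Also, the projection of $\mu$ to the span of $\Delta$ is the fundamental weight $\omega$ attached to $\tilde\alpha$.

Let $V_0\subset\gf^\mu$ be the $\lf$-module generated by $Y$. By \eqref{quad} the $\lf'$-module generated by $Y$ is $V_0+\vb V_0$. Its weights are stable under the longest element $w_0$ of the Weyl group of $\Delta$. Hence $\mu-w_0\mu=\omega-w_0\omega$ is a root. In a reduced irreducible root system the only roots which are sums of two fundamental weights are $\omega_1+\omega_n$ in $\mathsf A_n$ and $2\omega_1$ in $\mathsf C_n$. This determines $\Delta$ and $\tilde\alpha$.

Finally, $\gf_{-j\alpha}\ne0$ implies $\gf_{-j\alpha}Y\ne0$ by \eqref{inj}, and hence $j\le k$. On the other hand $\gf_{-k\alpha}\neq0$ by \eqref{quad} and \eqref{nonzero}. So $k$ is the coefficient of $\tilde\alpha$ in the highest root of $\Delta$.
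\end{proof}

\begin{lemma}\label{rank one}
If $\cH^1$ has a weight which is a multiple of $\alpha$, then $\Delta$ has type $\mathsf A_1$.
\end{lemma}

\begin{proof}
Assume $n\ge2$ in Lemma \ref{shape}, and let $S\in C^1$ be a cocycle of weight $m\alpha$. It vanishes on $\gf_{-\beta}$. We show that, after adding a coboundary, it vanishes on $\gf_{-\alpha}$ too. Then it is zero.

In the usual coordinates the restricted roots in $\gf_\alpha$ are the $e_1-e_j$ for $\mathsf A_n$ and the $e_1\pm e_j$ for $\mathsf C_n$, with $j\geq2$. In the latter case $\gf_{2\alpha}=\gf^{2e_1}$. Thus $\af\cap\lfn$ acts trivially on $\df$ and $\gf_{2\alpha}$, and it has no zero weight on $\gf_{-\alpha}$. This settles all cases except $m=2$.

Let $m=2$. By adding $dy$ for a suitable $y\in(\gf_{2\alpha})^\cf$ we achieve $B(SX,Z_0)=0$ for all $X$. Pairing the cocycle identity with $Z_0$ then shows that the $\lfn$-invariant form $t(X,X')=B(SX,X')$ on $\gf_{-\alpha}$ is symmetric.

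Suppose $t(X,\gf^{-\gamma'})\ne0$ for some $X\in\gf^{-\gamma}$. Then $\gamma+\gamma'$ is orthogonal to the roots of $\lf$. Hence either $\Delta$ has type $\mathsf A_2$ and $\gamma\ne\gamma'$, or $\Delta$ has type $\mathsf C_n$ and $\{\gamma,\gamma'\}=\{e_1\pm e_j\}$. In both cases $\epsilon=\gamma-\gamma'$ is a root of $\lf$, and $\ad X:\gf^\epsilon\to\gf^{-\gamma'}$ is injective by \eqref{inj}.

This map is bijective. For $\mathsf A_2$ all multiplicities are equal. For $\mathsf C_n$ take $Y$ as in the previous proof and $0\ne X'\in\gf^{-\gamma'}$. Then $XX'Y\ne0$ by \eqref{inj}, so $[X,X']\ne0$ by \eqref{quad}. Hence $\dim\gf^{\gamma'}\le\dim\gf^{2e_1}=\dim\gf^\epsilon$.

However, invariance and symmetry give $t(X,[E,X])=0$ for all $E\in\gf^\epsilon$. This contradiction shows that $t=0$.
\end{proof}

\subsection{Exclusion of extensions with lowest weight $\mu$}

\begin{proposition}\label{acute}
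Let $\hf_S$ be an atom with ray $\R_{\ge0}\alpha$. Then $S$ has no first order extension $D=\sum_{j\ge0}D_{\mu+j\alpha}$ in which $D_\mu$ is a cocycle with non-zero class.
\end{proposition}

\begin{proof}
Suppose that $D$ exists. By Lemmas \ref{shape} and \ref{rank one}, $\alpha=\tilde\alpha$ is a restricted root, $\vf=\gf^\alpha$ is abelian and centralizes $\lfn$, $\mu=\alpha+\beta$, and $\la\mu,\alpha^\vee\ra=1$. The lowest eigenvalue of $\alpha^\vee$ on $V$ is $-1$, so $V=\gf_\beta+\gf_\mu$. By \eqref{inj} every non-zero $X\in\vb$ is injective on $\gf_\mu$.

\smallskip
\emph{Step 1: normalizations.}
The projection $W\mapsto W_0$ to $\lf$ is an isomorphism $\ef\cap\qf\to\df$. Let $\psi_\mu$ be the map attached to the cocycle $D_\mu$ as in Lemma \ref{shape}. Since $D_\beta=0$, the definition of $\psi$ gives $\psi(W)=\psi_\mu(W_0)\in\gf_\mu$ for $W\in\ef\cap\qf$. Put $Y=\psi_\mu(Z_0)$, which is non-zero. After adding the trivial pair of $y=\psi_\mu(Z_1)$ we have, for $W\in\ef\cap\qf$,
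\begin{equation}\label{psi}
\psi(W)\in\gf_\mu,\qquad\text{and}\quad\psi(W)=\alpha(W_0)Y\ \text{ if }W_0\in\R Z_0+\R Z_1 .
\end{equation}

There is a unique $z\in\vf$ with $Z_0+z\in\ef$. It centralizes $\cf$ by uniqueness, and $e^{\ad z}(Z_0+z)=Z_0$. We conjugate $\hf'$, $\phi$ and $\psi$ by $\exp z$. This preserves \eqref{star} and \eqref{psi}, because $z$ kills $\gf_\mu$. So we may assume $Z_0\in\ef$. The new $\hf'$ is algebraic and of the same type, and $\hf'\ne\cf+\vb$ by Lemma \ref{gauge}.

For $X\in\vb$ write $\tilde X=X+X_0+X_1\in\hf'$ with $X_0\in\df$ and $X_1\in\vf$. Then
\[
\hat X:=[\tilde X,Z_0]=X-X_1\in\ef .
\]
Let $E\in\vf$ be the element with $Z_1+E\in\ef$.

\smallskip
\emph{Step 2: the equations.}
For $W=Z_1+E$, equation \eqref{star} reads $\psi([\tilde X,E])=(1+E)\phi(\tilde X)$. The left side lies in $\gf_\mu$ by \eqref{psi}. Hence
\begin{equation}\label{e1}
\phi(\tilde X)=\psi([\tilde X,E])\in\gf_\mu .
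\end{equation}
For $W=Z_0$ we now get $\psi(\hat X)=XY+X_0Y$.

Next let $X\ne0$ and $X'=[X_0,X]\in\vb$. Then $[\tilde X,\hat X]=\widehat{X'}+W'$, where $W'\in\ef\cap\qf$ and $W'_0=2[X_1,X]$. Thus \eqref{star} for $W=\hat X$ reads
\[
X'Y+X'_0Y+\psi(W')=XX_0Y+X_0XY+X\phi(\tilde X)+X_0^2Y+[X_1,X]Y .
\]
Its component in $\gf_\beta$ says that $X\big(2X_0Y+\phi(\tilde X)\big)=0$. Together with the component in $\gf_\mu$ we obtain
\begin{align}
\phi(\tilde X)&=-2X_0Y,\label{e2}\\
X'_0Y+\psi(W')&=X_0^2Y+[X_1,X]Y.\label{e3}
\end{align}

\smallskip
\emph{Step 3: $E=0$.}
Otherwise take $X=\theta E$ and put $r=|E|^2>0$. Then $[X,E]=rh_\alpha$, so $\phi(\tilde X)=r|\alpha|^2Y$ by \eqref{psi} and \eqref{e1}. Since $\tilde X$ is $B$-orthogonal to $Z_0$ and $Z_1+E$, we have $B(X_0,Z_0)=0$ and $B(X_0,Z_1)=r$. Now $h_\mu=\la\mu,\alpha\ra Z_0+|\mu|^2Z_1$. Further $X_0\in\mf+\af_L$, and $\mf$ acts by skew-symmetric operators. Therefore
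\[
\la X_0Y,Y\ra=B(X_0,h_\mu)\,|Y|^2=r|\mu|^2|Y|^2 .
\]
Then \eqref{e2} gives $|\alpha|^2=-2|\mu|^2$, which is absurd.

\smallskip
\emph{Step 4: $X_1=0$ for all $X$.}
By Step 3, \eqref{e1} and \eqref{e2} we have $X_0Y=0$ for all $X\in\vb$. So \eqref{e3} becomes $\psi(W')=[X_1,X]Y$. For $X,X''\in\vb$ the relation $B(\tilde X,\widehat{X''})=0$ says that $B(X_1,X'')=B(X,X''_1)$. Hence $X\mapsto\theta X_1$ is a self-adjoint endomorphism of $\vb$.

If it is not zero, let $X$ be an eigenvector with non-zero eigenvalue. Then $[X_1,X]=r'h_\alpha$ with $r'\ne0$. By \eqref{psi} we get $2r'|\alpha|^2=r'\la\mu,\alpha\ra=\frac12r'|\alpha|^2$, which is again absurd.

\smallskip
\emph{Step 5: conclusion.}
We now have $\hf'\subset\lf+\vb$. Its projection $\rf$ to $\lf$ is algebraic and contains $\lfn$, so it is reductive. It is orthogonal to $Z_0$ and $Z_1$, and hence to $h_\alpha$. Therefore $\rf$ acts on $\vb$ by skew-symmetric operators.

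Put $\wf=\hf'\cap\vb$. As $\hf'$ is algebraic, it has a Levi factor, which is also a Levi factor of $\rf+\vb$. By the conjugacy of Levi factors \cite{Mo2}, $\hf'=e^{\ad w}\rf+\wf$ for some $w\in\vb$. Since $\wf$ is $\rf$-stable, we may take $w\perp\wf$. The projection of $\hf'$ to $\vb$ is onto, so $\vb=[w,\rf]+\wf$. But $w$ is orthogonal to the right side. Thus $w=0$ and $\wf=\vb$. It follows that $\hf'=\cf+\vb$, contrary to Step 1.
\end{proof}

\section{The atoms}

This section describes the building blocks in Theorem \ref{main}. It is not needed for the proof of that theorem.

\begin{proposition}\label{atoms}
Let $\hf$ be an atom with leading weight $\sigma$, and put $J=\supp\sigma$. Then $|J|\le2$ and $\hf=\hf^J+\theta\uf_J$. The subspace $\ker\sigma\subset\af_L$ normalizes $\hf$, and the group of $\hat\hf=\hf+\ker\sigma$ has an orbit of codimension at most one on $G/K$.

Moreover, $\hat\hf$ is conjugate to $\rf+\wf$, where $\lf_1+\uf_1$ is a parabolic subalgebra with $\theta$-stable Levi part, $\rf\subset\lf_1$ is $\theta$-stable, $\wf\subset\uf_1$, and one of the following holds:
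\begin{enumerate}
\item $\wf=\uf_1$, and $(\lf_1,\rf)$ is a reductive real spherical pair;
\item $\rf\supset\lf_1\cap\sfr$, and the group of $\rf\cap\kf$ has an open orbit on the unit sphere of $\uf_1/\wf$.
\end{enumerate}
\end{proposition}

\begin{proof}
The assertions on $J$ follow from Proposition \ref{support} and Section \ref{sec deg}. Write $\hf=\hf_T$. As $\ker\sigma$ annihilates $T$, it normalizes $\hf$. The subspace $\kf+\hf_0+\ker\sigma$ has codimension at most one in $\gf$, by the Iwasawa decomposition. Since $\hf_0$ is a limit of $A_L$-conjugates of $\hf$, the same holds for $\kf+\Ad(a)\hat\hf$ with some $a\in A_L$. Thus the connected group $\hat H$ has an orbit of codimension at most one on $G/K$, and so has $K$ on $G/\hat H$.

By \cite{BT} the algebraic subalgebra $\hat\hf$ lies in a parabolic subalgebra whose unipotent radical $\uf_1$ contains the unipotent radical $\wf$ of $\hat\hf$. By \cite{Mo1,Mo2} we may assume, after conjugation, that there are $\theta$-stable Levi factors $\rf\subset\lf_1$. The slice representation of $\kf\cap\hat\hf=\rf\cap\kf$ at the base point of $G/\hat H$ is then
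\[
(\lf_1\cap\sfr)/(\rf\cap\sfr)\ \oplus\ \uf_1/\wf .
\]
Principal orbits are dense, so this representation has orbits of codimension at most one. The norms on the two summands are invariant, and hence one summand is zero.

If $\wf\neq\uf_1$ we obtain (ii). If $\wf=\uf_1$, an open $\hat H$-orbit on $G/P$ projects to an open orbit of the group of $\rf$ on the flag manifold of $L_1$. This is (i).
\end{proof}

Actions of cohomogeneity one on Riemannian symmetric spaces of non-compact type have been classified up to orbit equivalence; see \cite{SS} and the references there.

\begin{remark}\label{moduli}
The following groups are due to Berndt and Br\"uck \cite{BB}. Let $\gf=\mathfrak{su}(3,1)$, so that $\mf=\uf(2)$ acts on $\gf^\alpha\simeq\C^2$. For a real plane $W\subset\C^2$ the stabilizer $\mf_W$ is transitive on the unit circle of $W$. Hence
\[
\mf_W+\af+W^\perp+\gf^{2\alpha}
\]
is real spherical. It is conjugate to an atom, since $\gf$ has real rank one and the subalgebra contains no conjugate of $\nf$. It lies in only one minimal parabolic subalgebra, so the K\"ahler angle of $W$ is an invariant of its conjugacy class. This angle takes all values in $[0,\pi/2]$.
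\end{remark}

\section{The classification by real spherical systems}

We now prove Theorem \ref{main}. The results of Section \ref{sec two} will be applied to the Levi subalgebras $\lf_J$ with $|J|=2$, as Section \ref{sec deg} permits.

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Suppose that $\hf_T\neq\hf_{T'}$ are standard and have the same atoms. By Theorem \ref{glue}(i) and \eqref{SJ} we may assume $|\Pi|\le2$. The two cones coincide, and $T$ and $T'$ agree on the edges. Hence the cone is two-dimensional, and a minimal weight $\mu$ of $T-T'$ lies in its interior.

Write $\Pi=\{\alpha,\beta\}$ with $\la\mu,\alpha\ra>0$. By \eqref{hmu} and Lemma \ref{MC}(iii) the assumptions of Section \ref{sec two} hold, and $\mu=\beta+k\alpha$.

One of the two atoms has a leading weight $\sigma=a\alpha+b\beta$ with $a>kb$. Suppose $b>0$. Then $a\ge2$, so $\la\sigma,\beta\ra\le0$ by Proposition \ref{support}(ii). Hence $\la\sigma,\alpha\ra>0$ and $b=1$. Lemma \ref{shape}, applied to $\sigma$ and to $\mu$, gives $a=k$. This contradiction shows that $b=0$.

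Thus $S=T_{\{\alpha\}}=T'_{\{\alpha\}}$ defines an atom with ray $\R_{\ge0}\alpha$. The element $\sum_j(T-T')_{\beta+j\alpha}$ is a first order extension of $S$. Its lowest component is $T_\mu-T'_\mu$, whose class is non-zero. This contradicts Proposition \ref{acute}.
\end{proof}

\subsection{Existence}

\begin{lemma}\label{three}
Let $|J|=3$, and let $\cS$ be a set of atoms whose leading weights span $\R J$. Assume that any two members of $\cS$ whose supports lie in a common set of two simple roots form a realizable set. Then $|\cS|=3$.
\end{lemma}

\begin{proof}
Vectors in an open half-space with pairwise non-positive inner products are linearly independent. So it suffices to exclude that two different members have leading weights $\sigma,\tau$ with $\la\sigma,\tau\ra>0$. The supports of such $\sigma$ and $\tau$ meet, and each has at most two elements. By \eqref{hmu} we have $h_\alpha\in\df$ for all $\alpha\in J$.

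Suppose first that $\supp\sigma=\{\alpha\}$. Then the pair is realized by some $\hf_T$, and $\sigma,\tau$ span the two edges of its cone. Hence $\supp\tau=\{\alpha,\beta\}$ for some $\beta\ne\alpha$, and $\tau=\beta+k\alpha$ by Proposition \ref{support}(ii). The first order extension $\sum_jT_{\beta+j\alpha}$ of $T_{\{\alpha\}}$ has lowest component $T_\tau$, whose class is non-zero. This contradicts Proposition \ref{acute}.

So both supports have two elements, and $\sigma,\tau$ are restricted roots by Lemma \ref{shape}. They are different, since two atoms with the same ray do not form a realizable set. Hence $\sigma-\tau$ is a restricted root, say a positive one. Then $\tau<\sigma$, and the two supports coincide. By Lemma \ref{shape} this leaves only $\sigma=\beta+2\alpha$ and $\tau=\beta+\alpha$, with $\Delta$ of type $\mathsf C_n$, $n\ge2$. But then $\alpha=\sigma-\tau$ would be one of the roots $e_1\pm e_j$, and none of these is orthogonal to the roots of $\lf$.
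\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
(c)$\Rightarrow$(a). For $|J|\le3$ let $T(J)$ realize $\cS_J$. Its cone lies in the span of $J$, so it defines a standard subalgebra of $\lf_J$. For $I\subset J$ we have $T(J)_I=T(I)$ by \eqref{SJ} and part (i). Theorem \ref{glue} yields a standard subalgebra $\hf_T$ with $T_J=T(J)$. Hence $\cS(\hf_T)_J=\cS_J$ for $|J|\le3$. Every atom is supported on at most two simple roots, so $\cS(\hf_T)=\cS$.

(b)$\Rightarrow$(c). Let $|J|\le3$. If $\cS_J$ has at least three members, then any three of their rays are the edges of a pointed cone. So they span a space of dimension three, and $|\cS_J|=3$ by Lemma \ref{three}. Thus $|\cS_J|\le3$ in all cases, and $\cS_J$ is realizable.

(a)$\Rightarrow$(b). Let $\cS=\cS(\hf_T)$ and $|J|\le3$. We claim that the cone of $T_J$ is simplicial. This is clear if its dimension is at most two. Otherwise it follows from Lemma \ref{three}. That lemma applies because two members of $\cS$ supported in a set $I$ with $|I|=2$ make up all of $\cS_I=\cS(\hf_{T_I})$.

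Every subset of $\cS_J$ therefore corresponds to a face, and is realizable by Section \ref{sec deg}. Hence every subset of $\cS$ satisfies (c), and is realizable by the first implication.
\end{proof}

This completes the proof of Theorem \ref{main}. The assignment $\hf\mapsto(\qf,\cf,\cS(\hf))$ commutes with the action of $MA$, so Corollary \ref{bijection} follows with Proposition \ref{standard}.

We end by noting that the atoms also determine the normalizer in a simple way.

\begin{corollary}
Let $\hf$ be standard of type $(\qf,\cf)$. Its normalizer in $\gf$ is the sum of $\hf$ and the set of those elements of $\mf+\af$ which normalize $\cf$ and every member of $\cS(\hf)$.
\end{corollary}

\begin{proof}
Since $\gf=\hf+\pf$, it suffices to find the normalizer in $P$. By Proposition \ref{standard} this is $N_{MA}(\hf)(N\cap L)$, and $\nf\cap\lf\subset\hf$. The group $MA$ fixes all weights of $\af_L$. By Theorem \ref{main}(i), an element of $MA$ therefore normalizes $\hf$ if and only if it normalizes $\cf$ and each atom of $\hf$.
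\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} V. Alexeev and M. Brion, \emph{Moduli of affine schemes with reductive group action}, J. Algebraic Geom. \textbf{14} (2005), 83--117.

\bibitem{ACF} R. Avdeev and S. Cupit-Foutou, \emph{New and old results on spherical varieties via moduli theory}, Adv. Math. \textbf{328} (2018), 1299--1352.

\bibitem{BB} J. Berndt and M. Br\"uck, \emph{Cohomogeneity one actions on hyperbolic spaces}, J. Reine Angew. Math. \textbf{541} (2001), 209--235.

\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. \textbf{12} (1971), 95--104.

\bibitem{BG} M. Borovoi, with an appendix by G. Gagliardi, \emph{Equivariant models of spherical varieties}, arXiv:1710.02471.

\bibitem{BP} P. Bravi and G. Pezzini, \emph{Primitive wonderful varieties}, Math. Z. \textbf{282} (2016), 1067--1096.

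\bibitem{Br} M. Brion, \emph{Vers une g\'en\'eralisation des espaces sym\'etriques}, J. Algebra \textbf{134} (1990), 115--143.

\bibitem{CF} S. Cupit-Foutou, \emph{Wonderful varieties: a geometrical realization}, arXiv:0907.2852.

\bibitem{DKKS} P. Delorme, F. Knop, B. Kr\"otz and H. Schlichtkrull, \emph{Plancherel theory for real spherical spaces: construction of the Bernstein morphisms}, J. Amer. Math. Soc. \textbf{34} (2021), 815--908.

\bibitem{De} M. Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. \textbf{33} (1976), 271--272.

\bibitem{Ki} B. Kimelfeld, \emph{Homogeneous domains on flag manifolds}, J. Math. Anal. Appl. \textbf{121} (1987), 506--588.

\bibitem{KM} L. Knauss and C. Miebach, \emph{Classification of spherical algebraic subalgebras of real simple Lie algebras of rank 1}, J. Lie Theory \textbf{28} (2018), 265--307.

\bibitem{KKPS1} F. Knop, B. Kr\"otz, T. Pecher and H. Schlichtkrull, \emph{Classification of reductive real spherical pairs I. The simple case}, arXiv:1609.00963.

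\bibitem{KKPS2} F. Knop, B. Kr\"otz, T. Pecher and H. Schlichtkrull, \emph{Classification of reductive real spherical pairs II. The semisimple case}, arXiv:1703.08048.

\bibitem{KKSS} F. Knop, B. Kr\"otz, E. Sayag and H. Schlichtkrull, \emph{Simple compactifications and polar decomposition of homogeneous real spherical spaces}, Selecta Math. \textbf{21} (2015), 1071--1097.

\bibitem{KKS} F. Knop, B. Kr\"otz and H. Schlichtkrull, \emph{The local structure theorem for real spherical varieties}, Compos. Math. \textbf{151} (2015), 2145--2159.

\bibitem{KO} T. Kobayashi and T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. \textbf{248} (2013), 921--944.

\bibitem{Lo} I. Losev, \emph{Uniqueness property for spherical homogeneous spaces}, Duke Math. J. \textbf{147} (2009), 315--343.

\bibitem{Lu} D. Luna, \emph{Vari\'et\'es sph\'eriques de type A}, Publ. Math. IH\'ES \textbf{94} (2001), 161--226.

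\bibitem{Mo1} G. D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. \textbf{62} (1955), 44--55.

\bibitem{Mo2} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956), 200--221.

\bibitem{Ri} R. W. Richardson, \emph{Deformations of subalgebras of Lie algebras}, J. Differential Geom. \textbf{3} (1969), 289--308.

\bibitem{SS} V. Sanmart\'in-L\'opez and I. Solonenko, \emph{Classification of cohomogeneity-one actions on symmetric spaces of noncompact type}, arXiv:2501.05553.

\end{thebibliography}

\end{document}
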